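\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[hidelinks]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ttx}{\mathtt{x}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\title{Random groups of negative Euler characteristic\\ are linear of bounded degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Few-relator random groups are known to be linear, but the proof gives no control on the degree. We show that in negative Euler characteristic the degree is bounded independently of the length of the relators: with high probability, a subgroup of bounded index embeds in $\Sp_4(\CC)$. If there are sufficiently many generators, then the group itself embeds in $\Sp_4(\CC)$. The same holds in every odd characteristic.
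\end{abstract}

\section{Introduction}

One of the first things to ask about a finitely presented group is whether it is a group of matrices, and if so, of what size. This paper considers that question for a typical group with $n$ generators and $m$ relators, where $n$ and $m$ are fixed and the length $l$ of the relators tends to infinity.

The structure of such a group depends strongly on the sign of its Euler characteristic $\chi=1-n+m$. Sapir and \v{S}pakulov\'a \cite{SS11} showed that almost all one-relator groups with $\chi<0$ are residually finite and coherent. Kielak, Kropholler and Wilkes \cite{KKW22} proved coherence, and computed the $\ell^2$-Betti numbers, throughout the range $\chi<0$. Their conjecture about the remaining values of $\chi$ has since been settled by the work of Donoso-Echenique and Silva \cite{DS26} and of Fisher and S\'anchez-Peralta \cite{FS26}.

Linearity holds whatever the value of $\chi$, by theorems of Wise \cite{Wis04}, Agol \cite{Ago13} and Haglund--Wise \cite{HW08}. That argument passes through a special subgroup of uncontrolled index, and does not bound the degree. The results we know of concerning the degree are obstructions. Kozma and Lubotzky \cite{KL19} proved that it tends to infinity for random groups of any positive density. A generic two-generator one-relator group does not embed in $\SL_2(\CC)$; see \cite[Section 4.5]{But16}. Assuming the generalised Riemann hypothesis, Becker, Breuillard and Varj\'u have found the dimension of the variety of Zariski-dense representations of a few-relator random group in a fixed semisimple group (see the account in \cite{BG25}). There are no such representations when $\chi>0$, and there are positive-dimensional families of conjugacy classes when $\chi<0$. A dimension count does not, however, say whether any of them is faithful.

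We construct faithful representations of bounded degree whenever $\chi<0$. Throughout, $k$ is an uncountable algebraically closed field of characteristic other than $2$, for instance $\CC$.

\begin{introthm}\label{thm_A}
For each $n\geqslant 3$ there is a prime $p=p(n)$ such that, for all $1\leqslant m\leqslant n-2$, a random group $G$ with $n$ generators and $m$ relators satisfies the following with asymptotic probability $1$:
\begin{itemize}
\item some normal subgroup of index $p$ in $G$ embeds in $\Sp_4(k)$; and
\item $G$ embeds in $\GL_{4p}(k)$.
\end{itemize}
\end{introthm}

When the deficiency $n-m$ is large, no subgroup is needed.

\begin{introthm}\label{thm_B}
If $n-m\geqslant n^{0.998}+4$, then a random group with $n$ generators and $m\geqslant1$ relators embeds in $\Sp_4(k)$ with asymptotic probability $1$.
\end{introthm}

For given $m$, Theorem \ref{thm_B} covers all but finitely many $n$, so the degree in Theorem \ref{thm_A} can also be bounded in terms of $m$ alone. The constants have not been optimised. The proofs make no use of cube complexes or specialness, and so they also give a new route to linearity and residual finiteness for these groups. They do require a continuous family of representations, and we do not settle the case $\chi=0$. Nor do we know whether $\Sp_4$ can be replaced by $\SL_2$.

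Our starting point is the minimum and maximum conditions of \cite{KKW22}, which say that a map to $\Z$ has a single lowest and a single highest place on each relator. We replace the line by a tree, and fold each relator in half at two chosen places. A fold reduces the relator equations in $\SO_d$ to similar equations in $\SO_{d-2}$, at the cost of a transcendental parameter. Two folds solve the equations in $\SO_5=\Sp_4/\{\pm1\}$. The elements which fix a long segment of the first tree form a non-abelian free group, which the parameter of the first fold cannot detect. They are detected in $\SO_3$ by the parameter of the second fold.

Several of the ingredients are classical. The link between degenerating representations and trees goes back to Culler and Shalen \cite{CS83}. Proving faithfulness from the leading term in a transcendental is the method of Shalen \cite{Sha79}; see \cite{DT26} for recent work relating linearity of amalgams to transversality of flags. Our chords are a weighted form of Wise's walls \cite{Wis04}, the ping-pong is in the spirit of Tits \cite{Tit72}, and Brownian limits of relators are used in \cite{SS11,KKW22}.

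Section \ref{sec_Prelims} fixes conventions. In Section \ref{sec_Folding} we define the folding condition and build a representation from it, and in Section \ref{sec_Faithful} we prove that this representation is faithful. Section \ref{sec_Probability} shows that a cyclic cover of bounded degree of a random presentation satisfies the condition.

\section{Preliminaries}\label{sec_Prelims}

\subsection{Few-relator random groups}
We use the model of Arzhantseva and Ol'shanskii \cite{AO96}. The relators are $m$ independent, uniformly chosen, cyclically reduced words of length $l$ in the free group $F_n$ on $\ttx_1,\dots,\ttx_n$. An event has \emph{asymptotic probability $1$}, or holds \emph{with high probability}, if its probability tends to $1$ as $l\to\infty$.

We need the following form of the functional central limit theorem, which is Donsker's theorem applied to the excursions from a fixed state.

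\begin{theorem}\label{thm_CLT}
Let $(\xi_i)$ be an irreducible Markov chain with finitely many states, and let $f$ be a vector-valued function of the state, with stationary mean $\bar f$. Then $l^{-1/2}\sum_{i\leqslant tl}(f(\xi_i)-\bar f)$, for $t\in[0,1]$, converges in law to a possibly degenerate Brownian motion. For scalar $f$, the limit vanishes only if $f-\bar f$ sums to zero around every cycle of the chain.
\end{theorem}

\subsection{Quadratic spaces and trees}
Quadratic spaces will be non-degenerate and of odd dimension, over an algebraically closed field of characteristic other than $2$. \emph{Isometries are considered up to sign.} For an isotropic line $x$ put $N_x=x^\perp/x$. Isotropic lines $x,y$ are \emph{transverse} if they are not orthogonal. In that case they are the only isotropic lines in $x+y$, and there are canonical isometries
\begin{equation}\label{eq_Canonical}
N_x\cong (x+y)^\perp\cong N_y .
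\end{equation}
The unipotent radical of the stabiliser of $x$ acts simply transitively on the isotropic lines transverse to $x$. In dimension $3$, distinct isotropic lines are transverse.

Let $V=k^4$ with a symplectic form $\omega$, and let $W\subset\bigwedge^2V$ be the kernel of $\omega$. This is a quadratic space of dimension $5$, with isometry group $\Sp(V)/\{\pm1\}$. The Klein correspondence identifies isotropic lines of $W$ with Lagrangian planes of $V$, and transverse lines with complementary planes. We use the same symbol for both objects. The isotropic lines of $N_x$ correspond to the lines $\ell$ in the Lagrangian $x$. Under \eqref{eq_Canonical}, such a line corresponds to the Lagrangian $\ell\oplus(y\cap\ell^\perp)$ and to the line $y\cap \ell^\perp$ in $y$.

Let $K$ be an algebraic closure of $k((s))$, with its valuation. A space defined over $k$ has a standard lattice over the valuation ring of $K$. A non-zero $K$-linear map between two such spaces can be written $T=s^{-\lambda}T_0$, where $T_0$ is integral with non-zero reduction. We call $\lambda\in\Q$ the \emph{degree} of $T$, and the reduction of $T_0$ its \emph{leading term}. The same language applies with any algebraically closed field in place of $k$.

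The self-dual lattices in a $3$-dimensional quadratic space over $K$ form a tree with rational distances. It is the union of the Bruhat--Tits trees of $\mathrm{PGL}_2$ over the finite extensions of $k((s))$; see \cite[Chapter II]{Ser80}. The directions at a lattice are the isotropic lines in its reduction. If two such spaces with standard lattices are identified by an isometry $T$, then $T=\mathrm{diag}(s^{-\lambda},1,s^\lambda)$ in suitable bases of the lattices. Here $\lambda=\deg T$ is the distance between the lattices. If $\lambda>0$, then the leading term of $T$ has kernel $z^\perp$ and image $z'$, where $z$ and $z'$ are the directions in which the two lattices see each other.

\section{Folding conditions and representations}\label{sec_Folding}

\subsection{The folding condition}
Let $H$ be a finitely generated free group, let $A$ be a finite set of \emph{letters}, and let
\[\Gamma=(H*F(A))/\langle\!\langle r_1,\dots,r_q\rangle\!\rangle,\]
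where each $r_j$ is a cyclically reduced word in which elements of $A^{\pm1}$ alternate with possibly trivial elements of $H$. We think of a letter $a$ as an edge with an initial \emph{end} $a^0$ and a terminal end $a^1$.

A \emph{corner} is a place between two cyclically consecutive letters of a relator. It has a label $(e,h,f)$: the relator arrives along the end $e$, reads $h\in H$, and leaves along the end $f$. Read backwards, the label is $(f,h^{-1},e)$. The \emph{link} $\Lambda$ is the graph whose vertices, called \emph{germs}, are the pairs $(g,e)$ with $g\in H$ and $e$ an end. It has an edge joining $(g,e)$ to $(gh,f)$ for each $g\in H$ and each corner, labelled $(e,h,f)$. The \emph{type} of $(g,e)$ is $e$. Since the relators are cyclically reduced, $\Lambda$ has no loops.

A \emph{piece} is a word, beginning and ending with a letter, which occurs in two different places in the cyclic words $r_j^{\pm1}$. A function $w\colon A\to\R_{>0}$ assigns a \emph{$w$-length} to each word, elements of $H$ having length $0$.

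Assume that $A$ contains distinct letters $a_1,\dots,a_q,b,c_0,c_1$. Fix a function $w_*\colon A\to(1,2)$ whose values are linearly independent over $\Q$, and such that $w_*(c_i)<w_*(a_j)$ for all $i,j$.

\begin{defn}\label{def_Folding}
Let $P\geqslant1$ and $\delta>0$. The presentation satisfies the \emph{$(P,\delta)$-folding condition} if each $r_j$ has corners $t_j^0,u_j^0,t_j^1,u_j^1$, in this cyclic order, with the properties below. We call the $t_j^i$ \emph{primary tips} and the $u_j^i$ \emph{secondary tips}. All tips, and the two corners neighbouring each primary tip, are \emph{marked}.
\begin{enumerate}[(F1)]
\item The tip $t_j^i$ joins the ends $a_j^i$ and $c_i^0$, and the next letter beyond this occurrence of $c_i$ is $b$. The tip $u_j^i$ joins the ends $a_j^i$ and $b^0$.
\item No edge of $\Lambda$ coming from a marked corner lies on an embedded cycle of length at most $4$. No piece has more than $P$ letters.
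\item Let $\Delta_{ja}$ be the number of occurrences of $a^{\pm1}$ on the arc of $r_j$ from $t_j^0$ to $t_j^1$, minus the number on the complementary arc. Define $\Delta'$ likewise from the secondary tips. Both matrices have rank $q$, and there are $w,w'\colon A\to\Q\cap(1,2)$, within $\delta/P$ of $w_*$ on each letter, such that $\Delta w=\Delta'w'=0$.
\item The four arcs into which the tips cut $r_j$ have $w_*$-length at least $100P$, and the ratio of any two of these lengths is at most $1+\delta$.
\end{enumerate}
\end{defn}

Note that \emph{no piece passes through a marked corner}, since this would give a cycle of length $2$. The condition is designed for the following theorem, whose proof occupies the rest of this section and the next.

\begin{theorem}\label{thm_Folded}
There is $\delta>0$, depending only on $w_*$, such that $\Gamma$ embeds in $\Sp_4(k)$ whenever its presentation satisfies the $(P,\delta)$-folding condition for some $P$.
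\end{theorem}

From now on we assume the condition, with $\delta$ sufficiently small.

\subsection{Generic flags}
A \emph{cluster} is a component of the subgraph of $\Lambda$ consisting of all germs and the edges given by primary tips. It is either a single germ, or a star with centre of type $c_i^0$ and one leaf of each of the types $a_1^i,\dots,a_q^i$. In particular, distinct germs of a cluster belong to distinct letters, and germs of $b$ are alone in their clusters. The group $H$ acts freely on the set of clusters. By (F2), an edge which is not a primary tip joins two different clusters.

A germ is \emph{close} to a cluster if it lies in it, or is joined to it by an edge which is not a secondary tip.

We shall give each cluster a Lagrangian in $V$, denoted by the same symbol, and each germ $F$ a line $\ell_F$ in the Lagrangian $x_F$ of its cluster. Put $\pi_{x_F}(F)=\ell_F$, and for a cluster $y\neq x_F$ put
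\[\pi_y(F)=y\cap\ell_F^\perp,\qquad z(F,y)=\ell_F\oplus\pi_y(F).\]

\begin{lem}\label{lem_Flags}
There are a homomorphism $\sigma\colon H\to\Sp(V)$, injective modulo $\pm1$, and a $\sigma$-equivariant choice of the flags $\ell_F\subset x_F$, such that the following hold.
\begin{enumerate}[(1)]
\item Distinct clusters have transverse Lagrangians.
\item If $F$ and $F'$ are joined by a secondary tip, then $\ell_F\perp\ell_{F'}$.
\item If $F\neq F'$ are both close to $x$, then $\pi_x(F)\neq\pi_x(F')$.
\item The Lagrangian $z(F,y)$ is transverse to every cluster other than $x_F$ and $y$. It is transverse to $z(F',y')$ if $x_F,y,x_{F'},y'$ are distinct.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $\sigma$ freely, and also a flag for each germ $(1,e)$ with $e$ not of the form $a_j^i$. Equivariance determines the Lagrangians of all clusters. Provided that the Lagrangians at the two ends of each secondary tip are transverse, (2) then determines the remaining lines. The choices form an irreducible variety, on which (1), (3) and (4) are countably many Zariski-open conditions. As $k$ is uncountable, it suffices to satisfy each condition separately. Injectivity follows from (1). Observe that, with the Lagrangians fixed, any one line $\ell_F$ can be placed arbitrarily in $x_F$.

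We use the following \emph{split} choices. Write $V=k^2\oplus k^2$, with the form $[\,\cdot\,,\cdot\,]=\det$ on each summand. Take $\sigma=\sigma_1\oplus\sigma_2$, where $\sigma_i\colon H\to\SL_2(k)$ is injective modulo $\pm1$. Assign equivariantly to each cluster $x$ vectors $x^1,x^2\in k^2$, and let its Lagrangian be spanned by $(x^1,0)$ and $(0,x^2)$. For very general vectors, $[x^i,y^i]\neq0$ whenever $x\neq y$. This gives (1). A line in $x$ is spanned by $(x^1,\nu x^2)$, with $\nu\in k\cup\{\infty\}$, and in these coordinates $\ell\mapsto y\cap\ell^\perp$ is
\begin{equation}\label{eq_Mu}
\nu\mapsto-\mu(x,y)/\nu,\qquad\text{where }\mu(x,y)=[x^1,y^1]/[x^2,y^2].
\end{equation}

Consider (4). As $\ell_F$ varies, the isotropic lines $z(F,y)$ span $(x_F+y)^\perp\subset W$, and no third isotropic line is orthogonal to this space. This gives the first assertion. For the second, make a split choice in which all free coordinates $\nu$ are $0$. Each $z(F,y)$ is then spanned by $(x^1,0)$ and $(0,\tilde x^2)$, where $\{x,\tilde x\}=\{x_F,y\}$, and transversality is immediate.

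Now consider (3), first when $F$ and $F'$ have different types. If one of the types is neither $b^0$ nor of the form $a_j^i$, then the corresponding line can be moved while the other stays fixed, and we are done. Otherwise we may assume that $F$ has type $a_j^i$. Let $y$ be the cluster at the other end of the secondary tip at $F$. By \eqref{eq_Mu}, the ratio of the coordinates of $\pi_x(F)$ and $\pi_x(F')$ is, up to sign, a Laurent monomial in the coordinate of $\ell_{(1,b^0)}$ and in values of $\mu$. It has a factor $\mu(x_F,y)^{\pm1}$. Any other values of $\mu$ come from the secondary tip at $F'$, or from the edges making $F$ and $F'$ close to $x$. None of these edges joins a translate of the pair $\{x_F,y\}$, by (F2). Now $[x_F^1,y^1]$ is a non-degenerate bilinear form in two of the freely chosen vectors. It is therefore an irreducible polynomial, and it divides the bracket of no pair of clusters in another $H$-orbit. Hence the ratio is not identically $1$.

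It remains to treat $F=(h_1,e)$ and $F'=(h_2,e)$. For general $\sigma$ and $v\in V$, split choices show that $\omega(v,hv)\neq0$ if $h\neq1$. We claim also that $v,h_1v,h_2v$ are in general independent if $1,h_1,h_2$ are distinct. If not, fixing general data in the second summand gives scalars $\alpha,\beta$ such that $\sigma_1(h_2)=\alpha+\beta\sigma_1(h_1)$ for all $\sigma_1\colon H\to\SL_2(k)$. Then $h_1$ and $h_2$ commute, so they are distinct powers of some $h\neq 1$, and $\sigma_1(h)$ has only finitely many possible eigenvalues. This is false, since the trace of $\sigma_1(h)$ is not constant.

Let $v$ span $\ell_{(1,e)}$. If $x\notin\{x_F,x_{F'}\}$, then (3) asks that $x$ meet $\langle h_1v,h_2v\rangle$ trivially. This holds for general $x$ if $x$ is not in the orbit of $x_F$. If it is in that orbit, translate so that $x=x_{(1,e)}$. If $h_1$ or $h_2$ is trivial, use $\omega(v,hv)\neq0$. Otherwise take $x=\langle v,u\rangle$, with $u\in v^\perp$ outside the $3$-dimensional space $\langle v,h_1v,h_2v\rangle\neq v^\perp$.
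\end{proof}

\subsection{Solving the relators}
Write $g_d=d(d-1)/2=\dim\SO_d$.

\begin{defn}
A \emph{system} of dimension $d$ consists of a $d$-dimensional quadratic space $W_e$ for each end $e$, and an isometry $W_e\to W_f$ for each corner from $e$ to $f$. A \emph{solution} is a choice of isometries $W_{a^0}\to W_{a^1}$, for $a\in A$, such that the composite around each relator is the identity. The composite along a path is called \emph{transport}. A solution is \emph{regular} if the variety of solutions has local dimension $(|A|-q)g_d$ there.
\end{defn}

Fix either the primary or the secondary tips, with the corresponding weights from (F3), scaled to be integers. In this subsection `tip' refers to the chosen family, and $w$ to the scaled weights. Note that the tips, regarded as edges on the set of ends, form a forest.

Isotropic lines $x_e\subset W_e$ are \emph{admissible} if the isometry at a corner from $e$ to $f$ takes $x_e$ to $x_f$ when the corner is a tip, and to a line transverse to $x_f$ otherwise. Each corner then induces an isometry $N_{x_e}\to N_{x_f}$, directly in the first case and by \eqref{eq_Canonical} in the second. This is the \emph{reduced system}, of dimension $d-2$. A system of dimension $1$ has a unique solution, which is regular.

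Subdivide each letter $a$ into $w(a)$ \emph{steps}. Let $U=\langle v\rangle\oplus N\oplus\langle v^*\rangle$ be a standard space of dimension $d$, with $v,v^*$ a hyperbolic pair orthogonal to $N$. Place a copy of $U$ at each new subdivision point. At that point, assign the line $\langle v\rangle$ to the step leading towards $a^1$, and the line $\langle v^*\rangle$ to the other step. Every step now carries a line at each of its endpoints.

The tips cut a relator into two \emph{sides}, which have the same number of steps because $\Delta w=0$. A \emph{chord} joins two subdivision points, other than the tips, on opposite sides and at the same distance from a tip. The two steps at one end of a chord \emph{correspond} to the two steps at its other end in the evident way. Transport along a chord means transport around the relator, in either direction.

\begin{prop}\label{prop_Lift}
Suppose that a system of dimension $d\geqslant3$ over an algebraically closed field $K$ has admissible lines, and that a regular solution of the reduced system is given. Then the system has a regular solution over an algebraic closure of $K((\eps))$ with the following properties.
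\begin{enumerate}[(1)]
\item Transport along a step has degree $1$. Its leading term has kernel $x^\perp$ and image $x'$, where $x$ and $x'$ are the lines at the start and the end of the step.
\item Transport along a chord is integral. Its reduction matches the lines of corresponding steps, and on their orthogonal complements it is the transport of the given reduced solution.
\item If the system and the lines are defined over an algebraically closed subfield $k\subset K$, then so are the maps between lines in (2).
\end{enumerate}
If $d=5$ and the corner isometries are given lifts to $\Sp_4$, then the solution may be chosen to lift to a solution in $\Sp_4$.
\end{prop}

\begin{proof}
Let $\Theta_\tau$ be the isometry of $U$ which multiplies $v$ by $\tau$ and $v^*$ by $\tau^{-1}$, and fixes $N$. We look for a solution of the form
\[T_a=\phi_{a^1}\,\Theta_\eps^{\,w(a)}\,\phi_{a^0}^{-1},\]
with unknown isometries $\phi_e\colon U\to W_e$, giving one factor $\Theta_\eps$ to each step. Orient both sides of each relator from its first tip to its second. We identify the spaces at both ends of each step with $U$, using $\phi_e$ or the identity, and also exchanging $v$ with $v^*$ if the step runs against its letter. In these frames, transport along every step is $\Theta_\eps$.

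\smallskip
\emph{The equations.} Let $n(\alpha)$ and $n^*(\beta)$, for $\alpha,\beta\in N$, parametrise the unipotent radicals fixing $v$ and $v^*$. For the $i$th pair of corresponding steps of a relator, $1\leqslant i\leqslant J$, introduce unknowns $\alpha_i,\beta_i\in N$ and an unknown isometry $m_i$ preserving $\langle v\rangle$ and $\langle v^*\rangle$. Put
\[C_i^-=n(\alpha_i)\,m_i\,n^*(\eps\beta_i),\qquad C_i^+=n(\eps\alpha_i)\,m_i\,n^*(\beta_i).\]
For $\eps\neq0$ we have $C_i^+=\Theta_\eps C_i^-\Theta_\eps^{-1}$. Using the frames, view $C_i^-$ and $C_i^+$ as maps from one side to the other, at the start and at the end of the $i$th steps. Impose $J+1$ equations: $C_1^-$ and $C_J^+$ are the isometries at the two tips, and $C_i^+$ agrees with $C_{i+1}^-$ for $0<i<J$, where the spaces at a corner are identified by the corner isometry.

These equations, for all relators, define a variety $Z$ over the affine $\eps$-line. The dimension of the space of unknowns exceeds the number of scalar equations by
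\[D_0=(2|A|-q)g_d .\]
For $\eps\neq0$, the map $(\alpha_i,m_i,\beta_i)\mapsto C_i^-$ is an open immersion. The fibre of $Z$ is then an open subset of the variety of those $(\phi_e)$ for which $(T_a)$ is a solution, and the $C_i^\pm$ give the transports along chords.

\smallskip
\emph{The fibre at $\eps=0$.} We work where the lines $\phi_{a^0}\langle v\rangle$ and $\phi_{a^1}\langle v^*\rangle$ are transverse at all corners other than tips. Now $C_i^-$ stabilises $\langle v\rangle$, $C_i^+$ stabilises $\langle v^*\rangle$, and both have Levi part $m_i$. The first equation says that the lines match at the first tip, and it determines $\alpha_1$ and $m_1$. The equation between $C_i^+$ and $C_{i+1}^-$ forces this map to take one transverse pair of lines to another. By simple transitivity of the unipotent radical, it determines $\beta_i,\alpha_{i+1},m_{i+1}$ from $m_i$. The actions of $m_i$ and $m_{i+1}$ on $N$ are related by \eqref{eq_Canonical} on the two sides. The last equation says that the lines match at the second tip, determines $\beta_J$, and prescribes $m_J$.

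So this part of the fibre is the variety of those $(\phi_e)$ for which
\begin{enumerate}[(i)]
\item the lines match at the $2q$ tips;
\item the maps induced by the $\phi_{a^1}\phi_{a^0}^{-1}$ solve the reduced system of these lines; and
\item for each relator, the remaining discrepancy in $m_J$ is trivial.
\end{enumerate}
Given (ii), the discrepancy acts trivially on $N$, so it has the form $\Theta_{\theta_j}$. Replacing each $\phi_{a^1}$ by $\phi_{a^1}\Theta_{\tau_a}$ preserves (i) and (ii), and multiplies $\theta_j$ by $\prod_a\tau_a^{\Delta_{ja}}$ or its inverse. Since $\Delta$ has rank $q$, condition (iii) can be met, and has codimension $q$, on every orbit of this torus.

Choose $(\phi_e)$ inducing the given lines and the given reduced solution, and rescale to meet (iii). This is a point $z_0\in Z$. Condition (i) has codimension $2q(d-2)$, because the tips form a forest. Over the given lines, (ii) has codimension $qg_{d-2}$ at $z_0$, by regularity. As $2(d-2)+g_{d-2}+1=g_d$, the fibre at $\eps=0$ has local dimension at most $D_0$ at $z_0$.

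\smallskip
\emph{Lifting.} Every component of $Z$ has dimension at least $D_0+1$. There is therefore a curve in $Z$ through $z_0$ on which $\eps$ is not constant. A branch of this curve is an integral point over a finite extension of $K((\eps))$, with reduction $z_0$. By upper semicontinuity, the fibre of $Z$ has dimension $D_0$ at this point. The fibres of $(\phi_e)\mapsto(T_a)$ have dimension $|A|g_d$, so the resulting solution is regular. Property (1) follows from the form of $\Theta_\eps$, and (2) from the description of $z_0$.

For (3), choose the $\phi_e$ at $z_0$ to send $v$ and $v^*$ to vectors defined over $k$. The scalars by which the $m_i$ act on $v$ are then products of pairings of such vectors and their inverses. So they lie in $k$, as do the $\theta_j$, and we may take $\tau_a\in k$.

For the last assertion, take the $\phi_e$, the $m_i$ and the equations in $\Sp_4$, and lift $\Theta$ to a one-parameter subgroup in $\sqrt\tau$. The Levi subgroup is now $\GL_2$. The kernel of its action on $N$ is its centre, which is this one-parameter subgroup. The argument is otherwise unchanged.
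\end{proof}

\section{Faithfulness}\label{sec_Faithful}

Take the data of Lemma \ref{lem_Flags}. Define a system of dimension $5$ over $k$ by putting $W_e=W$, and letting a corner $(e,h,f)$ act by $\sigma(h)^{-1}$. By part (1) of the lemma, the Lagrangians are admissible lines for the primary tips. By parts (2) and (3), the $\ell_F$ are admissible lines for the secondary tips in the reduced system.

We apply Proposition \ref{prop_Lift} twice. The secondary tips give a regular solution of the $3$-dimensional system over $K=\overline{k((s))}$. The primary tips then give a homomorphism
\[\rho\colon\Gamma\to\Sp_4\big(\overline{K((\eps))}\big)\]
extending $\sigma$. In particular, $H$ embeds in $\Gamma$.

Let $X$ be the universal cover of the presentation complex of $\Gamma$, with each copy of the Cayley tree of $H$ collapsed to a point. We call these points the \emph{vertices} of $X$. Each has link $\Lambda$, and carries a copy of $W$ defined over $k$, together with the flags of its germs. Subdivide the edges into steps and draw the chords in every cell, using the \emph{primary} tips. Lengths will be measured with the unscaled $w$ and $w'$.

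A path made of chords is \emph{horizontal}, and is \emph{reduced} if no chord is followed by its reverse. Transport along it is integral with respect to $\eps$. We call its reduction, which is a map over $K$, the \emph{residual transport}. Our main task is to find the leading term of residual transport with respect to $s$. We rescale degrees in $s$ to undo the scaling of $w'$.

\subsection{Galleries}
The solution of the $3$-dimensional system identifies all the spaces $N_x\otimes K$ around the boundary of a cell. So each cell has a tree of lattices, and the trees of two cells are identified across any common edge. The standard lattices give a map from the boundary of a cell to its tree. By Proposition \ref{prop_Lift}(1), an edge labelled $a$ goes to a geodesic of length $w'(a)$, which we parametrise proportionally. The direction of a germ $F$, viewed in $N_x$ for either cluster $x$ of its corner, is $\pi_x(F)$.

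By admissibility, the image of the boundary backtracks only at the two secondary tips. Since it is closed, \emph{both boundary arcs between the secondary tips map isometrically, for $w'$, onto the same segment}.

Each side of a cell contains one secondary tip. A \emph{forward path} from an endpoint of a chord is a boundary arc which ends at the secondary tip on the other side, and does not pass through the secondary tip on its own side. There is one forward path, unless the endpoint is a secondary tip, in which case there are two.

The \emph{geodesic} of a chord is the segment between the images of its endpoints. The \emph{depth} of a chord is the $w$-distance from its endpoints to the nearer primary tip. The chord is \emph{short} if its depth is at most $20P$, and \emph{long} otherwise. The \emph{arc} of a short chord is the boundary arc joining its endpoints through the nearer primary tip.

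\begin{lem}\label{lem_Chord}
The geodesic of a chord is the image of an initial part of each of its forward paths. For a short chord it is the isometric image of the arc. For a long chord it has length at least $30P$.
\end{lem}
\begin{proof}
The four arcs in (F4) have length $(1+O(\delta))Q$, for both $w$ and $w'$, where $Q\geqslant100P$. If the depth $D$ is at most $Q/2$, then the boundary arc through the nearer primary tip avoids the secondary tips. It is an initial part of both forward paths, and maps to a geodesic of length $(2+O(\delta))D$. If $D>Q/2$, then the two endpoints map within $(1/2+O(\delta))Q$ of opposite ends of a segment of length $(2+O(\delta))Q$. A forward path runs isometrically to the far end of this segment, so it passes the image of the other endpoint.
\end{proof}

Suppose that a chord ends at a vertex, at a corner with clusters $x_F$ and $y$, and that a forward path starts along the germ $F$. By the lemma, the direction of the geodesic in $(x_F+y)^\perp$ is $z(F,y)$. We call this the \emph{direction} of the chord at that vertex.

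\begin{defn}
A \emph{gallery} is a non-trivial reduced horizontal path between vertices such that, whenever two consecutive chords meet at a vertex, they have forward paths starting along the same germ.
\end{defn}

Consecutive cells of a gallery share an edge, which either contains the meeting point of the chords in its interior or begins with the common germ. We use these edges to identify all the trees. The \emph{overlap} of two consecutive chords is the maximal common initial part, in $X$, of their forward paths from the meeting point. It is trivial exactly when these paths start in opposite directions inside an edge.

An overlap lies in a piece, because the gallery is reduced. So it has length at most $2P$, and it does not pass through a marked corner of either cell. Removing from the geodesic of a chord the images of the overlaps at its ends therefore leaves a closed segment, the \emph{core}. The core of a long chord has length at least $26P$. The core of a short chord contains the image of its primary tip, and may consist of that point alone.

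\begin{lem}\label{lem_Gallery}
The concatenation of the cores of a gallery is a non-trivial geodesic. It begins and ends in the directions of the first and last chords.
\end{lem}
\begin{proof}
The first and last cores are non-trivial. Consider two non-trivial cores separated by $r-1\geqslant0$ trivial ones. We must show that they leave their common point in different directions. If one of the $r$ overlaps between them is trivial, then $r=1$ and the cores leave in opposite directions along an edge.

Otherwise all $r$ overlaps end at the same vertex. Let $F_1,\dots,F_r$ be the germs along which they arrive there. Let $F_0$ and $F_{r+1}$ be the germs along which the forward paths of the two outer chords continue. Then
\begin{equation}\label{eq_Germs}
F_0,F_1,\dots,F_r,F_{r+1}
\end{equation}
is a path in $\Lambda$. Its inner edges are the primary tips of the chords with trivial cores. Its two outer edges are not secondary tips, as forward paths do not pass through these. Maximality of the overlaps gives $F_{i-1}\neq F_{i+1}$.

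Thus $F_1,\dots,F_r$ is an embedded path in a cluster $x$, and $r\leqslant3$. We have $F_0\neq F_{r+1}$: this has been noted for $r=1$, and for $r\geqslant2$ equality would put the tip $F_1F_2$ on a cycle of length at most $4$. Both $F_0$ and $F_{r+1}$ are close to $x$. The two directions are $\pi_x(F_0)$ and $\pi_x(F_{r+1})$, which differ by Lemma \ref{lem_Flags}(3).
\end{proof}

The \emph{length} of a gallery is the length of this geodesic.

\subsection{Leaves}
A \emph{leaf} is a gallery which meets vertices only at its two ends. At each endpoint of each chord of a leaf, call one of the two steps \emph{up} and the other \emph{down}, in such a way that corresponding steps agree and consecutive chords agree. The leaf is \emph{one-sided} if all its chords are short, and the forward paths at its two ends either both start up or both start down.

\begin{lem}\label{lem_Margin}
Let $S$ be a leaf of length $\lambda$ inside a gallery. Let $\kappa,\kappa'$ be the $w'$-lengths of the overlaps at its two ends, taken to be $0$ at an end of the gallery. Then $\lambda>2\max(\kappa,\kappa')$. If $S$ is not one-sided, then $\lambda>2\kappa+2\kappa'$.
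\end{lem}
\begin{proof}
By symmetry it suffices to prove (a) that $\lambda>2\kappa$, and (b) that $\lambda>2\kappa+2\kappa'$ when $S$ is not one-sided. We may assume $\lambda\leqslant8P$, so all chords of $S$ are short. Their cores, taken in the gallery $S$, are the images of parts of their arcs. These parts form an edge path $\gamma$ in $X$, without backtracking and of $w'$-length $\lambda$.

Define the \emph{height} of a point on the arc of a chord to be its $w$-distance along the arc to the nearer endpoint, with positive sign if the forward paths start up and negative sign otherwise. Heights agree along overlaps. So height is a continuous function on $\gamma$, which vanishes at both ends and changes monotonically at unit $w$-speed along each edge. Let $D$ and $D'$ be the depths of the first and last chords. We may suppose that the height at the first tip is $D$. In case (b), the height at the last tip is then $-D'$. Hence the $w$-length of $\gamma$ is at least $2D$ in case (a), and at least $2D+2D'$ in case (b).

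Call the first overlap \emph{relevant} in case (a), and both overlaps relevant in case (b). Let $\zeta\in\Z^A$ count the letters of $\gamma$, minus twice the letters of the relevant overlaps. We must show $\zeta\cdot w'>0$. An overlap lies in the half of an arc leading to its tip, so $\zeta\cdot w\geqslant0$. Also $\|\zeta\|_1\leqslant12P$, so $\zeta\cdot w$, $\zeta\cdot w'$ and $\zeta\cdot w_*$ differ by at most $24\delta$.

If a relevant overlap stops short of the tip, then $\zeta\cdot w\geqslant2$ and we are done. Otherwise each relevant overlap is a single letter, since the corners next to the tip are marked. Call these letters $f$ and, in case (b), $f'$. The negative coordinates of $\zeta$ now sum to at least $-4$, so $\zeta\cdot w_*$ lies in a closed discrete subset of $\R$ depending only on $w_*$. For small $\delta$ it follows that either $\zeta\cdot w'>0$ or $\zeta\cdot w_*=0$. In the latter case $\zeta=0$ by linear independence, and it remains to exclude this.

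If $\zeta=0$ then the height estimate is an equality. In case (a), $\gamma$ has two edges labelled $f$, the first ascending and the second descending. In case (b), it ascends along $f$, descends along $f$ and $f'$ in some order, and ascends along $f'$.

We make an observation. Suppose that $\gamma$ follows the first arc as far as a vertex at or beyond its tip, where that arc goes on to descend along a germ $F_1$. \emph{If $\gamma$ also descends from this vertex, then it does so along a germ in the cluster of $F_1$.} Indeed, if $\gamma$ leaves the arc there, then it continues along the germ $F_{r+1}$ of \eqref{eq_Germs}. The overlaps all ascend to the vertex. So the arc containing $F_r$ and $F_{r+1}$ can descend along $F_{r+1}$ only if this corner is its primary tip.

Apply this at the first tip. The first two edges of $\gamma$ have distinct germs in one cluster, so they have different labels. This excludes (a). In case (b) it shows that $f\neq f'$ and that one of them is some $a_j$. Reversing $S$ if necessary, we may assume $f=a_j$. After its tip, the first arc runs along a letter $c_i$. Since $w(c_i)<w(a_j)=D$, it then passes through a marked corner into a letter $b$. No overlap passes through this corner, so $\gamma$ follows the arc as far as the corner, and $f'=c_i$. By the observation, the third edge of $\gamma$ is labelled $b$. But it must be labelled $a_j$, a contradiction.
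\end{proof}

\subsection{Leading terms}

\begin{prop}\label{prop_Horizontal}
Residual transport along a non-trivial reduced horizontal path between vertices has positive degree. Its leading term has kernel $z^\perp$ and image $z'$, where $z$ and $z'$ are the directions of the first and last chords at the ends of the path.
\end{prop}
\begin{proof}
Cut the path at its vertices into leaves $S_1,\dots,S_r$, of lengths $\lambda_1,\dots,\lambda_r$. If $S_iS_{i+1}$ is a gallery, let $\kappa_i>0$ be the $w'$-length of the overlap between the two leaves. Otherwise let $\kappa_i=0$. Put $\kappa_0=\kappa_r=0$.

At each end of $S_i$, the space $W$ splits over $k$ as $(x+y)\oplus(x+y)^\perp$, where $x,y$ are the clusters of the corner. By Proposition \ref{prop_Lift}(2), residual transport along $S_i$ respects these splittings. Write it as $E_i+L_i$, where $E_i$ vanishes on $(x+y)^\perp$ and $L_i$ vanishes on $x+y$. By Proposition \ref{prop_Lift}(3), $E_i$ has degree $0$. We expand $(E_r+L_r)\cdots(E_1+L_1)$.

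\smallskip
First we claim that, for $i\leqslant j$,
\begin{equation}\label{eq_Degree}
\deg(L_j\cdots L_i)=\sum_{t=i}^j\lambda_t-2\sum_{t=i}^{j-1}\kappa_t>0,
\end{equation}
and that the kernel and image of the leading term are given by the directions at the two ends of $S_i\cdots S_j$.

Suppose that this path is a gallery. At an intermediate vertex, let $x$ be the cluster of the common germ. The projection from $(x+y)^\perp$ to $(x+y')^\perp$ is the identification of both spaces with $N_x$, which is how the trees were identified. So the claim is Lemma \ref{lem_Gallery}.

In general the path is a concatenation of galleries. It suffices to show that the directions $z(F,y)$ and $z(F',y')$ of two chords meeting at a vertex with $\kappa_t=0$ are transverse, for then the product of the leading terms is non-zero. If the two corners have no cluster in common, this is Lemma \ref{lem_Flags}(4). Suppose that they share a cluster $x$. At a corner which is a secondary tip, choose the forward germ lying in $x$. Then $F$ and $F'$ are close to $x$, and they are distinct as $\kappa_t=0$. The two directions project to $\pi_x(F)\neq\pi_x(F')$ in $N_x$, so they are transverse. This proves the claim.

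\smallskip
It remains to show that every other non-zero term of the expansion has smaller degree than $L_r\cdots L_1$. By \eqref{eq_Degree}, it is enough to show that each maximal run $E_j\cdots E_i$ in such a term satisfies
\begin{equation}\label{eq_Run}
\lambda_i+\dots+\lambda_j>2(\kappa_{i-1}+\dots+\kappa_j).
\end{equation}
There is one more summand on the right than on the left. If one of the $\kappa_t$ vanishes, match each of the others with the adjacent leaf on the side towards it, and apply Lemma \ref{lem_Margin}. If some $S_t$ in the run is not one-sided, match it with both $\kappa_{t-1}$ and $\kappa_t$, and match the rest in the same way. In both cases \eqref{eq_Run} follows.

In the remaining case, $\kappa_{i-1},\dots,\kappa_j$ are positive and $S_i,\dots,S_j$ are one-sided. The term then contains $L_{j+1}E_j\cdots E_iL_{i-1}$. Let $x_t$ be the cluster of the common forward germ of $S_t$ and $S_{t+1}$. One-sidedness means that $E_t$ maps the line $x_{t-1}$ to $x_t$, and so $E_t(x_{t-1}^\perp)=x_t\subset x_t^\perp$. The image of $L_{i-1}$ lies in $x_{i-1}^\perp$, and $L_{j+1}$ kills $x_j$. Hence the term is zero.
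\end{proof}

\begin{lem}\label{lem_Transverse}
Let $e\eta e'$ be a path in $X$, where $e$ and $e'$ are steps and $\eta$ is horizontal, possibly trivial. Suppose that no horizontal path joins the start of $e$ to the end of $e'$. Then residual transport along $\eta$ takes the line at the end of $e$ to a line transverse to the line at the start of $e'$.
\end{lem}
\begin{proof}
If two steps leave the same point and carry the same line there, then their other ends are joined by a horizontal path. Indeed, the steps are equal or are linked by primary tips, and we may use the chords nearest to these tips. Similarly, the far ends of corresponding steps at the two ends of a chord either coincide or are joined by the next chord.

We induct on the number of chords in $\eta$, which we may assume reduced. If $\eta$ is trivial, then the two lines are distinct by the first remark, and hence transverse. Suppose that the line of $e$ is one of the two lines at the start of the first chord. By the two remarks and Proposition \ref{prop_Lift}(2), we may delete this chord and replace $e$ by a step at its other end, changing neither the hypothesis nor the conclusion. This always applies if $\eta$ starts inside an edge. The same holds at the end of $\eta$.

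We are left with a path $\eta$ between vertices, where the clusters of $e$ and $e'$ are not clusters of the first and last corners respectively. By Proposition \ref{prop_Horizontal} and Lemma \ref{lem_Flags}(4), the pairing in question has non-zero leading term.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_Folded}]
Let $o$ be the vertex of $X$ with stabiliser $H$. As $\rho$ is injective on $H$, it suffices to show that $\rho(g)\neq1$ when $go\neq o$. For this we show that transport from $o$ to $go$ is not defined over $k$.

Join $o$ to $go$ by a path $\eta_0e_1\eta_1\cdots e_r\eta_r$, where the $\eta_i$ are horizontal, the $e_i$ are steps, and $r$ is minimal. If $r=0$, then the residual transport has positive degree in $s$, by Proposition \ref{prop_Horizontal}. If $r>0$, then minimality allows us to apply Lemma \ref{lem_Transverse} to each $e_i\eta_ie_{i+1}$. By Proposition \ref{prop_Lift}(1), the product of the leading terms with respect to $\eps$ is then non-zero, so the transport has degree $r$ in $\eps$.

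Thus $\rho$ is faithful. Its matrix entries generate a finitely generated field, and this field embeds in $k$.
\end{proof}

\section{Probability}\label{sec_Probability}

To obtain (F2), we shall place the marked corners at very long elements of $H$. To obtain (F3), such corners must be plentiful, so $H$ must have nearly full growth rate. At the same time, we need more letters than relators. Passing to a finite cover reconciles these two demands. In this section $\eta=1/500$, and logarithms are to base $2n-1$.

Let $Y$ be a connected regular cover of the $n$-petalled rose, of finite degree $p$. A connected subgraph $Y_0$ containing all vertices is \emph{ample} if it omits at least $pm+3$ edges, and there are $c,C>0$ such that, for all large $t$, any two vertices are joined by at least $c(2n-1)^{(1-\eta)t}$ reduced paths in $Y_0$ with length in $(t,t+C]$.

\begin{lem}\label{lem_Ample}
If $m\leqslant n-2$ and $p$ is large enough in terms of $n$, then every connected cyclic cover of degree $p$ has an ample subgraph. If $n-m\geqslant n^{1-\eta}+4$, then the rose itself has one.
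\end{lem}
\begin{proof}
At least $(2n-1)^{t-3}$ reduced words of length $t\geqslant3$ begin and end with $\ttx_1$. Among them is a set $\mathcal U$ of at least $(2n-1)^{t-3}(2t+1)^{-n}$ words with the same image in $\Z^n$. Let
\[\mathcal W=\{u\,\ttx_2\,v^{-1}\ttx_2^{-1}\mid u,v\in\mathcal U\}.\]
These words have length $T=2t+2$, they are trivial in $\Z^n$, and any concatenation of them is reduced. Fix $t=t(n)$ so large that $|\mathcal W|\geqslant(2n-1)^{(1-\eta)T}$.

In a cyclic cover, these words lift to loops at a base vertex. Let $Y_0$ be the union of these loops with a spanning tree. Concatenating $j$ loops, and adding paths in the tree at both ends, gives $|\mathcal W|^j$ distinct reduced paths between any two given vertices, with lengths within $2p$ of $jT$. Moreover $Y_0$ has at most $p-1+T|\mathcal W|$ edges, out of $pn\geqslant pm+2p$. So it is ample once $p\geqslant T|\mathcal W|+2$.

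For the second statement take $n-m-3$ petals, and note that $2(n-m-3)-1\geqslant(2n-1)^{1-\eta}$.
\end{proof}

Fix $Y$ and an ample subgraph $Y_0$. Let $H=\pi_1Y_0$, let $A$ be the set of omitted edges, and let $q=pm$. Since $|A|\geqslant q+3$, we may fix letters $a_j,b,c_0,c_1$ and a function $w_*$ as in Section \ref{sec_Folding}. The random relators have $q$ lifts $r_1,\dots,r_q$ to $Y$. If these are closed, then collapsing a spanning tree of $Y_0$ turns them into a presentation, of the form considered in Section \ref{sec_Folding}, for a normal subgroup of index $p$ in the random group.

\begin{prop}\label{prop_Probability}
Let $\delta>0$ and $P=\lceil9\log l\rceil$. The probability that the lifts are closed but fail the $(P,\delta)$-folding condition tends to $0$.
\end{prop}
\begin{proof}
A reduced word is cyclically reduced with probability bounded away from $0$. So it suffices to prove the assertions below, with high probability, for independent uniform reduced words. We do not condition on the lifts being closed. Each lift is then a non-backtracking random walk on $Y$. This is an irreducible Markov chain on the oriented edges, with uniform stationary distribution.

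\smallskip
\emph{Pieces.} Two occurrences of a cyclic subword of length greater than $P$ contain two occurrences of an ordinary subword of length $\lceil3\log l\rceil$. For given positions and orientations, this has probability at most $l^{-3}$, because each symbol of the later occurrence is determined by earlier symbols. (A word cannot overlap its inverse inside a reduced word.) There are $O(l^2)$ pairs of positions. So with high probability no word of length greater than $P$ occurs twice in the relators and their inverses. In particular, no piece has more than $P$ letters.

Call a corner \emph{large} if its path in $Y_0$ has length greater than $3P$. An embedded cycle of length at most $4$ in $\Lambda$ gives a closed path in the universal cover of $Y_0$, made of at most four such paths. As this cover is a tree, the path of a large corner would share a segment of length greater than $P$ with one of the others. The two would then be the same lift of the same corner, that is, the same edge of $\Lambda$. Thus (F2) holds provided that all marked corners are large.

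\smallskip
\emph{Tips.} Consider paths in $Y$ of the four shapes
\[b\,g_1\,a_j^{-1}\,g_2\,c_0\,g_3\,b,\qquad b\,g_1\,a_j\,g_2\,c_1\,g_3\,b,\qquad a_j^{-1}g_1\,b,\qquad a_j\,g_1\,b,\]
where the $g_i$ are reduced paths in $Y_0$ with length in $(3P,3P+C]$. They provide candidates for $t_j^0,t_j^1,u_j^0,u_j^1$ respectively, satisfying (F1) and with all marked corners large.

Fix a shape. No path of this shape is a prefix of another, and the walk can reach its first edge from any state in a bounded number of moves. By ampleness, whatever its past, the walk traverses such a path within its next $O(\log l)$ moves with probability at least a constant times $(2n-1)^{-9\eta P}$. This exceeds $l^{-1/6}$ for large $l$, as $81\eta<1/6$. So a given stretch of length $l^{1/4}$ misses the shape with probability at most $\exp(-l^{1/12}/O(\log l))$. With high probability, every such stretch of every lift contains all the shapes.

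\smallskip
\emph{Weights.} Let $\Phi_j(t)\in\Z^A$ count the traversals of each letter, in either direction, by the first $\lfloor tl\rfloor$ edges of $r_j$. Let $\mathbf1\in\R^A$ be the vector of ones. The lifts of one relator are translates of a single walk, and different relators are independent. So Theorem \ref{thm_CLT} shows that the processes
\[l^{-1/2}\big(\Phi_j(t)-tl\,\mathbf1/(pn)\big),\qquad 1\leqslant j\leqslant q,\]
converge jointly to a possibly degenerate Brownian motion $(B_1,\dots,B_q)$.

Each single $B_j$ is non-degenerate in $\R^A$. Indeed, suppose that $f\cdot B_j=0$, and extend $f$ by zero to the edges of $Y_0$. Then $f-\bar f$ sums to zero on every cyclically reduced loop. A loop in $Y_0$ gives $\bar f=0$, and a loop which leaves $Y_0$ only once, along $a$, gives $f(a)=0$.

Choose distinct $\theta_1,\dots,\theta_q\in(0,1/4)$. Let $\psi_j$ equal $1$ on $[\theta_j,\theta_j+1/2]$ and $-1$ on the rest of $[0,1]$, and put $\Psi_j=\int_0^1\psi_j\,dB_j$. For $f_1,\dots,f_q\in\R^A$,
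\[\operatorname{Var}\Big(\sum_jf_j\cdot \Psi_j\Big)=\int_0^1\operatorname{Var}\Big(\sum_j\psi_j(t)\,f_j\cdot B_j(1)\Big)\,dt .\]
The functions $\psi_j$ are linearly independent, so this vanishes only if every $f_j\cdot B_j(1)$ vanishes, that is, only if every $f_j$ is zero. Thus the matrix $\Psi$ with rows $\Psi_j$ is a non-degenerate Gaussian. As $|A|-1\geqslant q$, its restriction to $\mathbf1^\perp$ has rank $q$ almost surely.

Choose $t_j^0$ within $O(l^{1/4})$ of position $\theta_jl$ on $r_j$. The point which lies half the total $w_*$-length further on is at position $(\theta_j+1/2+o(1))l$. Choose $t_j^1$ within $O(l^{1/4})$ of that point. Then
\[\Delta w_*=O(l^{1/4}).\]
Brownian paths are continuous, so the restriction of $l^{-1/2}\Delta$ to $\mathbf1^\perp$ converges in law to that of $\Psi$. Hence, with high probability, $\Delta$ has rank $q$ and its $q$ singular values are at least $l^{9/20}$. It follows that $w_*$ lies within $O(l^{-1/5})$ of $\ker\Delta$. Rational vectors are dense in this kernel, and $l^{-1/5}=o(\delta/P)$, so we obtain $w$ as in (F3).

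The same argument with $\theta_j+1/4$ in place of $\theta_j$ gives the secondary tips and $w'$. The four tips occur in the required order, and each of the four arcs carries a proportion $1/4+o(1)$ of the $w_*$-length of $r_j$, which is of order $l$. This gives (F4).
\end{proof}

The two theorems of the introduction now follow.

\begin{proof}[Proof of Theorem \ref{thm_A}]
Let $p=p(n)$ be a prime which is large enough for Lemma \ref{lem_Ample}. Each of the finitely many epimorphisms $F_n\to\Z/p$ defines a cover with an ample subgraph. For each of these, fix $w_*$ and take $\delta$ from Theorem \ref{thm_Folded}. By Proposition \ref{prop_Probability}, with high probability the folding condition holds in every one of these covers in which the relators lift to loops.

Since $m<n$, some epimorphism kills all the relators. The kernel of the induced map $G\to\Z/p$ embeds in $\Sp_4(k)$ by Theorem \ref{thm_Folded}. The representation of $G$ induced from this embedding is faithful and has degree $4p$.
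\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_B}]
By Lemma \ref{lem_Ample} we may take $Y$ to be the rose. Proposition \ref{prop_Probability} and Theorem \ref{thm_Folded} then apply to the random group itself.
\end{proof}

\end{document}
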